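\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BV}{\mathbb V}\newcommand{\BW}{\mathbb W}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}\newcommand{\fX}{\mathfrak X}\newcommand{\sW}{\mathsf W}
\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}
\newcommand{\HT}{\mathrm{HT}}\newcommand{\Nm}{\mathrm{Nm}_{F/\BQ}}
\newcommand{\Lie}{\mathrm{Lie}}\newcommand{\Pic}{\mathrm{Pic}}\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\av}{\operatorname{av}}\newcommand{\wt}{\operatorname{wt}}

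\begin{document}
\title[Arithmetic special divisors at arbitrary level]{Modularity of arithmetic special divisors for unitary Shimura varieties of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Kudla's modularity problem for special divisors, in the explicit form posed by Qiu, on unitary Shimura varieties over any CM field. The hermitian space, the level, the integral model and the Schwartz function are arbitrary, and the variety need not be proper; only modular curves are left out. The constants to be added to the arithmetic special divisors are sums of local integrals of Hodge--Tate periods. We deduce that Qiu's modularity conjecture holds after a correction of its constant term, and fails without it. The proof rests on a product formula for meromorphic modular forms with special divisors.
\end{abstract}
\maketitle
\tableofcontents

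\section{Introduction}

Let $E$ be a CM field with maximal totally real subfield $F$. Let $V$ be a hermitian space over $E$ that has signature $(n,1)$ at one infinite place and is positive definite at the others. Let $X$ be the Shimura variety of $U(V)$ of level $K$, with Hodge bundle $L$. A finite adelic vector $x$ whose norm $q(x)$ is a totally positive element of $F$ defines a special divisor $Z(x)$ on $X$. For every $K$-invariant Schwartz function $\phi$, Liu \cite{Liu} showed that
\[
-\phi(0)[L]+\sum_{x \bmod K}\phi(x)[Z(x)]\,\mathbf q^{q(x)}
\]
is a holomorphic modular form of weight $n+1$ with values in $\Ch^1(X)_\BC$. Kudla \cite{Kud04} asked for arithmetic extensions of the $Z(x)$ with the same property.

Qiu \cite[Problem 4.3.3]{Qiu} gave the question a precise form. Let $\wh Z(x)$ be the normalized admissible extension of $Z(x)$, in the sense of S.~Zhang \cite{Zha}, on an integral model. The problem is to find explicit constants $\fa$ and $e(x)$, the latter a sum of local terms, such that
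\begin{equation}\label{series}
\phi(0)\big(-[\ol L]+\fa\big)+\sum_{x\bmod K}\phi(x)\big([\wh Z(x)]+e(x)\big)\,\mathbf q^{q(x)}
\end{equation}
is modular for all $\phi$. The main theorem of \cite{Qiu} concerns the weaker Problem 4.3.4 there, in which the constants may depend on $\phi$. It has the following hypotheses.
\begin{itemize}
\item $X$ is proper.
\item $E/\BQ$ is tame, or Galois, or contains an imaginary quadratic field; and $E/F$ is unramified above $2$ and at the places ramified over $\BQ$.
\item At every nonsplit place, $K$ is the stabilizer of a self-dual or an (almost) $\varpi$-modular lattice, and the model is smooth.
\item At the ramified places, $\phi$ is essentially the characteristic function of that lattice.
\end{itemize}
Conjecture 4.4.17 of \cite{Qiu} predicts that the last hypothesis is unnecessary.

In this paper we solve both problems without any of these hypotheses, and we settle the conjecture. We only leave out modular curves, where already the degrees of the $Z(x)$ do not give a holomorphic modular form.

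For $F=\BQ$ and suitable lattice levels, arithmetic modularity is due to Kudla, Rapoport and Yang \cite{KRY}, Bruinier, Burgos Gil and K\"uhn \cite{BBK}, and Howard and Madapusi Pera \cite{HMP} in orthogonal cases. In unitary cases it is due to Bruinier, Howard, Kudla, Rapoport and Yang \cite{BHKRY} and He, Shi and Yang \cite{HSY}. For general $F$, Mihatsch and W.~Zhang \cite{MZ} and Z.~Zhang \cite{ZZ} proved modularity after pairing with certain $1$-cycles. S.~Zhang \cite{Zha} obtained a modular lifting at every level, but its normalization involves the heights of the special divisors, which are left uncomputed. Guo \cite{Guo2,Guo3} has recently computed the modular height of $X$, and the CM height in Qiu's constant term, under hypotheses on $E/F$ and on the lattice that include Qiu's.

We first state the results, and then describe the proof.

\subsection{Main result}

\subsubsection{Admissible divisors}
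Suppose for the moment that $X$ has a regular projective model with an ample extension of $L$. Together with the Petersson metric, this gives a metrized line bundle $\ol L$. At each place $w$ of $E$ there is a probability measure $\mu_w$ proportional to $c_1(\ol L)^n$. For finite $w$ it is Chambert-Loir's measure, carried by the components of the special fiber. The Green functions $g_{Z,w}$ of $\wh Z$ have harmonic curvature and satisfy $\int g_{Z,w}\,d\mu_w=0$. We use only a formal property of $Z\mapsto\wh Z$ (Definition \ref{lifting}), so our results also cover non-regular models and toroidal compactifications.

\subsubsection{Hodge--Tate periods}
Let $w$ be a finite place of $E$, above the place $v$ of $F$. At infinite level, every $x\in V_v$ defines a $w$-adic section $\HT_w(x)$ of $L$. These sections are the coordinates of Scholze's period map to $\BP^n$. We call $\mu_w$ a \emph{Hodge--Tate measure} if it comes from a metric pulled back along this map. This is the case for the Hodge bundle of any model that carries the universal abelian scheme. Put
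\[
u_v(x)=\sum_{w|v}\int\log\|\HT_w(x)\|_w\,d\mu_w-\rho_v ,
\]
where the constant $\rho_v$ is read off at a fixed CM cycle $P$ of degree one; see \eqref{uv}. Let $\eta$ be the quadratic character of $E/F$. Let $\lambda(j)=2L'(j,\eta^j)/L(j,\eta^j)$ for the finite $L$-function, and let $\lambda_v(j)$ be its local analog. Put $\mathsf h=[F:\BQ]\sum_{j=1}^n1/j$ and
\begin{align}
\ell(x)&=\log\Nm q(x)+\sum_{v\nmid\infty}\big(u_v(x)-\lambda_v(1)+\lambda_v(n+1)\big),\label{ell}\\
\fa&=\ol L\cdot P+\mathsf h-\lambda(1)+\lambda(n+1).\label{fa}
\end{align}
We will see that almost all terms of \eqref{ell} vanish.

\subsubsection{Generating series}
Let $d(x)=\deg Z(x)/\deg X$, with degrees taken with respect to $L$.

\begin{thm}[Theorem \ref{main}]\label{intro1}
If the $\mu_w$ are Hodge--Tate measures, then \eqref{series} with $e(x)=-d(x)\ell(x)$ is a holomorphic modular form of weight $n+1$ for every $\phi$. On an arbitrary model, replace the finitely many other $\mu_w$ by $K$-invariant Hodge--Tate measures. Then the same holds with
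\[
e(x)=-d(x)\ell(x)-\sum_w\int g_{Z(x),w}\,d\mu_w .
\]
\end{thm}

Such measures always exist. Every $K$-stable lattice in $V_w$ gives one, and for it the integral of $\log\|\HT_w(x)\|_w$ is the logarithm of the lattice norm of $x$, up to an additive constant.

Qiu's series has corrections $\mathfrak e_t$ in place of the $e(x)$, formed from the derivative of an Eisenstein series. We recover it when the period map sends each $\mu_w$ to the rational isotropic points. We call such measures \emph{ordinary}.

\begin{thm}[Theorem \ref{main2}, Corollary \ref{conj}]\label{intro2}
If all $\mu_w$ are ordinary, then for every $\phi$ the series
\[
\phi(0)\big(-[\ol L]+\ol L\cdot P+\mathsf h-\lambda(1)\big)+D(\phi)+\sum_{t}\big([\wh Z_t(\phi)]+\mathfrak e_t\big)\mathbf q^t
\]
is modular. Here $D$ is an explicit sum of local distributions supported on the isotropic cones. This applies to the models of \cite{Qiu}, and proves \cite[Conjecture 4.4.17]{Qiu} with a corrected constant term.
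\end{thm}

The distribution $D$ is not a multiple of $\phi\mapsto\phi(0)$, so the conjecture fails as originally stated. The constant term in the main theorem of \cite{Qiu} needs the same correction when $\phi$ varies at split places. That theorem is not used here.

\subsection{Sketch of the proof}
A linear relation among $L$ and the $Z(x)$ is given by a meromorphic modular form $\Psi$. In view of Liu's theorem, we have to compute $\sum_w\int\log\|\Psi\|_w\,d\mu_w$. The answer is the product formula of Theorem \ref{product}. For $F=\BQ$, its archimedean term is the unitary analog of the integral computed by Kudla \cite{Kud03}. Its shape recalls Colmez's product formula for CM periods \cite{Col}.

Since $\sum_w\log\|\Psi\|_w(P)$ is known, it suffices to compare $\mu_w$ with $P$ at each place. At good places and at infinity, this comparison is made by the derivative of a theta-Eisenstein series. This method, and the use of regular test functions, go back to \cite{GZ,YZZ,Yuan,Qiu}.

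At the bad nonsplit places we use no integral model and compute no intersection multiplicity. Instead we prove a Jensen formula: the integral of $\log\|\Psi\|_w$ minus the matching combination of the $\log\|\HT_w(x)\|_w$ is the same for all Hodge--Tate measures. It follows from a proportionality principle for the period map, proved in Appendix A. The Jensen formula allows us to apply powers of a Hecke operator to $\Psi$, and to concentrate $\mu_w$ near the fiber of the period map through $P$. The Hecke translates of $P$ equidistribute in that fiber, so the two sides agree in the limit. For modular curves, such equidistribution was studied in \cite{HMR}. The limit also removes the need for holomorphic projection.

\section{Some notations and conventions}

\subsection{}
Places of $F$ are denoted by $v$ and places of $E$ by $w$, with residue cardinalities $q_v$ and $q_w$. Absolute values are normalized as in the product formula, and metrics at $w$ refer to $|\cdot|_w$. So at an infinite place, $\|\cdot\|_w$ is the square of a hermitian norm. For a finite set $S$ of finite places, let $\lambda^S(j)=\lambda(j)-\sum_{v\in S}\lambda_v(j)$.

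\subsection{}
Let $\BV$ be a totally positive incoherent hermitian space over $\BA_E$ of rank $n+1\ge2$, and let $H=U(\BV^\infty)$. Fix an orthogonal decomposition
\[
\BV=\BW\oplus V^\sharp(\BA_E),\qquad x=(x_1,x_2),
\]
with $\BW$ incoherent of rank one and $V^\sharp$ defined over $E$. For $v$ nonsplit, let $W^{(v)}$ be the space over $E$ that differs from $\BW$ exactly at $v$, and let $V^{(v)}=W^{(v)}\oplus V^\sharp$. Fix a lattice $\Lambda=\Lambda_1\oplus\Lambda_2\subset\BV^\infty$ that is self-dual at all split places. Automorphic quotients $[\,\cdot\,]$ carry probability measures.

We use the standard additive character $\psi$ and self-dual Haar measures. For $t\ne0$, these give the sphere $\BV_v^t=\{q=t\}$ a fiber measure $d_tx$. For $t\in F_{>0}$, the sphere $\BV^{\infty,t}$ is one $H$-orbit, and we give it the measure
\[
d\sigma=\prod_{v|\infty}\frac{(2\pi)^{n+1}t_v^n}{n!}\prod_{v\nmid\infty}d_tx_v .
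\]
Let $\cS_+=\bigoplus_{t\in F_{>0}}\cS(\BV^{\infty,t})$.

\subsection{}
Let $G=U(1,1)$, with the usual elements $n(b)$, $m(a)$ and Weyl element $\mathsf w$, as in \cite[Section 2]{Qiu}. Let $\delta(n(b)m(a)k)=|a|_E$ in the Iwasawa decomposition. The Weil representation of a space of rank $r$ is
\[
\omega(m(a))\phi=\chi(a)|a|_E^{r/2}\phi(a\,\cdot),\qquad \omega(n(b))\phi=\psi(bq)\phi,\qquad\omega(\mathsf w)\phi=\gamma\wh\phi .
\]
A function on $\BV^\infty$ is always completed by the Gaussian $e^{-2\pi q}$ at infinity. Let $\sW_t(g_\infty)$ be the value of its $\omega(g_\infty)$-translate at a vector of norm $t$. Let $\mathcal A_{\rm hol}$ be the space of holomorphic automorphic forms on $G$ of the corresponding weight.

The Eisenstein series $E(s,g,\phi)$ is formed from the section $\delta(g)^s\omega(g)\phi(0)$. For a local section $f$, put
\[
W_{t}(f)=\gamma_v^{-1}\int_{F_v}f(\mathsf wn(b))\psi_v(-tb)\,db .
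\]
For $f(g)=\omega(g)\phi_v(0)$, this is the integral of $\phi_v$ over the sphere. As $\prod_v\gamma_v=-1$,
\begin{equation}\label{Et}
E_t(0,g,\phi)=-\sW_t(g_\infty)\int_{\BV^{\infty,t}}\omega(g^\infty)\phi\,d\sigma\qquad(t\in F_{>0}).
\end{equation}
Let $E'_{t,\rm f}(0,g,\phi)$ be the part of $E_t'(0,g,\phi)$ in which the derivative falls on a finite place.

\subsection{}\label{Hecke}
Let $v_0$ be a place above a rational prime that splits completely in $E$. Put $K_0=U(\Lambda_{v_0})$ and $H_0=K_0\cdot\mathrm{SL}_{n+1}(F_{v_0})$. Choose a symmetric, compactly supported, $K_0$-bi-invariant probability measure on $H_0$, with rational weights, whose support contains $K_0$ and generates $H_0$. Let $T$ be the corresponding Hecke operator. On the $K_0$-invariants of a unitary representation, $T$ is self-adjoint with spectrum in $(-1,1]$, and it fixes only the $H_0$-invariant vectors. So $T^k$ converges strongly to the projection onto them.

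\begin{lem}\label{equi}
Let $V'/E$ be hermitian of dimension $n+1$, and let $f\in L^1([U(V')])$ be $K_0$-invariant. Then $T^kf$ converges in $L^1$ to a function of the determinant. The convergence is uniform if $V'$ is anisotropic and $f$ is continuous.
\end{lem}
\begin{proof}
By strong approximation, an $H_0$-invariant function factors through the determinant. This proves the first claim in $L^2$, and then in $L^1$ by density. In the second case the $T^kf$ are equicontinuous, since $T$ commutes with translations away from $v_0$.
\end{proof}

\section{Theta-Eisenstein series}

\subsection{Test functions}\label{test}
Fix $t\in F_{>0}$. Call $v$ \emph{unramified} if $E_v/\BQ_p$ and the splitting characters are unramified, $\Lambda_v$ is self-dual, and $t$ is a unit at $v$. Let $S$ be a finite set of finite places containing all the other finite places. We also require $S$ to contain an unramified place $v_0$ as in \ref{Hecke}, and nonsplit places of two different residue characteristics.

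Let $\phi=\phi_1\otimes\phi_2\ge0$ be a pure tensor with $\int_{\BV^{\infty,t}}\phi\,d\sigma>0$. We take $\phi_v=1_{\Lambda_v}$, except for nonsplit $v\in S$, where we require
\begin{equation}\label{reg}
t-q(x_2)\in q(\BW_v-\{0\})\quad\text{for all }x_2\in\operatorname{supp}\phi_{2,v}.
\end{equation}
The characteristic function of a small neighborhood of a point of $\BV_v^t-V^\sharp_v$ will do. For a $K_0$-invariant function $\varphi$ on $\BV_{v_0}^t$, write $\phi[\varphi]=\phi^{v_0}\otimes\varphi$.

Let $\mathrm E_1(r)=\int_r^\infty e^{-s}ds/s$. For nonsplit $v\notin S$ and $y\in V^{(v)}$ with $y_1\neq0$, put
\[
\kappa_v(y)=\begin{cases}\mathrm E_1(4\pi|q(y_1)|_v),&v\mid\infty,\\
\big(v(q(y_1))+1\big)\,1_{\cO_{F_v}}(q(y_1))\,1_{\Lambda_{2,v}}(y_2)\log q_v,&v\nmid\infty.\end{cases}
\]
For $\phi'=\phi[\varphi]$, define
\[
\Theta_v(\phi')=\int_{[U(W^{(v)})]}\sum_{y\in V^{(v)},\,q(y)=t}\kappa_v(y)\,\phi'^{\,v}(h^{-1}y)\,dh .
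\]
Let $\Theta(\phi')$ be the sum of the $\Theta_v(\phi')$ over all nonsplit $v\notin S$, the infinite places included. Finally, put
\begin{gather*}
N_v=n\int_0^\infty\mathrm E_1(4\pi t_v\rho)(1+\rho)^{n-1}d\rho\qquad(v\mid\infty),\\
C^S(t)=\log\Nm t-\mathsf h+\lambda^S(1)-\lambda^S(n+1),\\
\beta(x)=\sum_{v\in S}\log|q(x_1)|_v+\sum_{v|\infty}N_v+C^S(t).
\end{gather*}

\begin{prop}\label{analytic}
Let $\varphi\in\cS(\BV^t_{v_0})^{K_0}$ and $\phi_k=\phi[T^k\varphi]$. Then
\[
\Theta(\phi_k)-\int\phi_k\,\beta\,d\sigma\longrightarrow0\qquad(k\to\infty).
\]
\end{prop}

\subsection{Fourier coefficients}
Put $f_1(s)=\delta^s\,\omega(\cdot)\phi_1(0)$ and $f_2=\omega(\cdot)\phi_2(0)$. Let $M$ be the intertwining operator, and let $\mathrm{Eis}(f)$ be the Eisenstein series of a section $f$. As in \cite[Section 6.4]{YZZ} and \cite[Section 3.3]{Qiu}, we consider
\[
I(s,g)=E(s,g,\phi_1)\,\theta(g,\phi_2),\qquad J(s)=\mathrm{Eis}\big(f_1(s)f_2\big)+\mathrm{Eis}\big(Mf_1(s)\cdot f_2\big).
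\]

\begin{lem}\label{coeff}
Let $g=m(a)$ with $a\in E_{v_0}^\times$, and let $\phi'=\omega(g)\phi$. Then
\[
I_t'(0,g)=-2\sW_t(1)\,\Theta(\phi'),\qquad J_t'(0,g)=-2\sW_t(1)\int_{\BV^{\infty,t}}\phi'\beta\,d\sigma .
\]
\end{lem}
\begin{proof}
Translate all sections on the right by $g$, and write $W_{v,b}(s)=W_b(f_{1,v}(s))$. For finite $v\notin S$ and $b$ integral, and for infinite $v$, we have respectively
\begin{align*}
W_{v,b}(s)&=L(1+2s,\eta_v)^{-1}\sum_{j=0}^{v(b)}\big(\eta_v(\varpi_v)q_v^{-2s}\big)^j,\\
W_{v,b}(s)&=\frac{(2\pi)^{1+2s}}{\Gamma(1+s)\Gamma(s)}\int_{r>\max(0,-b)}(r+b)^sr^{s-1}e^{-2\pi(2r+b)}dr .
\end{align*}
Suppose that $\BW_v$ does not represent $b$. Then $W_{v,b}(0)=0$, and $W'_{v,b}(0)$ is respectively
\[
(1+q_v^{-1})(v(b)+1)\log q_v,\qquad 2\pi e^{-2\pi b}\,\mathrm E_1(4\pi|b|).
\]
The factors $1+q_v^{-1}$ and $2\pi$ are the volumes of the spheres in $W^{(v)}_v$.

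Now $I_t'(0,g)$ is a sum over $y_2\in V^\sharp$ of terms containing $E'_b(0,g,\phi_1)$, where $b=t-q(y_2)$. By \eqref{reg}, $b$ is nonzero and is represented by $\BW_v$ for all $v\in S$. The derivative of $E_b=-\prod_vW_{v,b}$ vanishes unless exactly one place $v$ fails to represent $b$. In that case we apply the Siegel--Weil formula for $W^{(v)}$ \cite{Ich}. It says that the product of the local sphere integrals is twice the $[U(W^{(v)})]$-average of the sum over rational vectors of norm $b$. This gives the first formula.

For the second, recall the local functional equation
\[
W_b(M_vf)=c_v(s)\,\eta_v(b)|b|_v^{-2s}\,W_b(f)
\]
for sections $f$ of the same type as $f_{1,v}(s)$. Up to sign, $c_v(s)^{-1}$ is Tate's factor $\gamma(2s,\eta_v,\psi_v)$, and the product of all $c_v(s)$ is $1$ in the sense of analytic continuation. Let $\epsilon_v=\eta_v(\det\BW_v)$, so that $\prod\epsilon_v=-1$, and let $M_v^*=\epsilon_vc_v(s)^{-1}M_v$. Put $B_v(s)=W_t(f_{1,v}(s)f_{2,v})$ and $B_v^*(s)=W_t(M_v^*f_{1,v}(s)\cdot f_{2,v})$. Since $f_{2,v}(\mathsf wn(b))$ is the Fourier transform of the sphere integrals of $\phi'_{2,v}$,
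\begin{align*}
B_v(s)&=\int_{V_v^\sharp}W_{v,b}(s)\,\phi'_{2,v}(x_2)\,dx_2,\\
B_v^*(s)&=\int_{V_v^\sharp}\epsilon_v\eta_v(b)|b|_v^{-2s}\,W_{v,b}(s)\,\phi'_{2,v}(x_2)\,dx_2,
\end{align*}
with $b=t-q(x_2)$. These identities hold by Fubini for small $s$ with $\mathrm{Re}\,s>0$ and $\mathrm{Re}\,s<0$ respectively. They persist near $s=0$, because there $W_{v,b}(s)=O(|b|^{-1/4})$ as $b\to0$.

We have $\epsilon_v\eta_v(b)=1$ exactly when $\BW_v$ represents $b$. Hence $B_v^*(0)=B_v(0)$ and
\begin{multline}\label{BB}
\tfrac12(B_v-B_v^*)'(0)=\int_{\BV_v^t}\phi'_v\log|q(x_1)|_v\,d_tx\\+\int_{\epsilon_v\eta_v(b)=-1}W'_{v,b}(0)\,\phi'_{2,v}(x_2)\,dx_2 .
\end{multline}
For $v\in S$ the last integral is zero, by \eqref{reg}. For $v\mid\infty$, the Gaussian on $V_v^\sharp$ has integral $(2\pi)^nr^{n-1}e^{-2\pi r}/(n-1)!$ over the sphere of norm $r$. So the two integrals in \eqref{BB}, divided by $B_v(0)$, are
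\[
nt_v^{-n}\int_0^{t_v}(t_v-b)^{n-1}\log b\,db=\log t_v-\sum_{j=1}^n\frac1j\qquad\text{and}\qquad N_v .
\]
Outside $S$, we have $B_v(s)=L(n+1+2s,\eta_v^{n+1})^{-1}$, and $M_v^*$ takes $f_{1,v}(s)$ to $f_{1,v}(-s)$ times $L(1-2s,\eta_v)/L(1+2s,\eta_v)$. Therefore
\[
J_t(s,g)=-\frac{\prod_{v\in S\cup\infty}B_v(s)}{L^S(n+1+2s,\eta^{n+1})}
+\frac{L^S(1-2s,\eta)}{L^S(1+2s,\eta)}\cdot\frac{\prod_{v\in S\cup\infty}B^*_v(s)}{L^S(n+1-2s,\eta^{n+1})}.
\]
Differentiating and using \eqref{BB} gives the second formula.
\end{proof}

\subsection{Hecke limits}
\begin{lem}\label{decay}
Let $\mathcal E=I'(0)-J'(0)$. Then $\mathcal E_t(m(a))\to0$ as $|a|\to0$ in $E_{v_0}^\times$.
\end{lem}
\begin{proof}
The two series in $J$ are holomorphic at $s=0$. For $n\ge2$ they converge. For $n=1$ a residue would lie in a one-dimensional representation, which the weight at infinity excludes.

On a Siegel set, $I(s)$ differs from $(f_1(s)+Mf_1(s))f_2$ by a rapidly decreasing function. So does $J(s)$, apart from its intertwining terms, which have size $\delta^{(1-n)/2\pm s}$. Hence $\mathcal E$ and all its derivatives are $O(\log\delta)$ at the cusps, and lie in $L^2([G])$. The $\mathrm{SL}_2(F_{v_0})$-invariant component of $\mathcal E$ factors through the determinant, so it has no $t$-th coefficient, and we discard it. By the Howe--Moore theorem \cite{HM}, the right translates of $\mathcal E$ by $m(a)$ then tend weakly to $0$.

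Let $\mathcal E^a(g)=\int_{\cO_{F_{v_0}}}\mathcal E(g\,n(b)m(a))\,db$. For $|a|\le1$, these functions are invariant under the Iwahori subgroup at $v_0$, so they have a common level. They are bounded in every Sobolev norm and tend weakly to $0$. Thus they tend to $0$ locally uniformly. Finally, $\mathcal E_t(m(a))=\mathcal E^a_t(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{analytic}]
Put $\mathcal D(\varphi)=\Theta(\phi[\varphi])-\int\phi[\varphi]\beta\,d\sigma$. Let $\varphi_a$ be the restriction of $1_{\Lambda_{v_0}}(a\,\cdot)$ to the sphere; it vanishes if $|a|>1$. The two lemmas give
\[
\mathcal D(\varphi_a)=o(|a|^{-(n+1)/2})=o(|a|^{-n})\qquad(|a|\to0).
\]
Also, $|\mathcal D(\varphi_a)|$ is bounded when $|a|$ is fixed, since the center of $G$ has compact automorphic quotient.

The $K_0$-orbits on the sphere are the sets $O_a$, $|a|\le1$, where both components of $ax\in\BV_w\oplus\BV_{\ol w}$ are primitive. The function $1_{O_a}$ is an alternating sum of four $\varphi_{a'}$ with $a/a'\in\{1,\varpi\}^2$, and $O_a$ has volume $\asymp|a|^{-n}$. So $\mathcal D(1_{O_a})/\mathrm{vol}(O_a)$ is bounded, and tends to $0$ with $|a|$.

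The $L^1$-norm of $T^k\varphi$ is bounded. It remains to see that its mass on $\bigcup_{|a|\ge\epsilon}O_a$ tends to $0$. This set is compact modulo the center of $H_{v_0}$. The quotient of the sphere by the center is a homogeneous space of $H_0$ of infinite volume. So its $L^2$-space has no invariant vectors, and \ref{Hecke} applies to the pushforward of $|\varphi|$.
\end{proof}

\section{Special divisors}

\subsection{Generating series}
Let $X_K$, for $K\subset H$, be the Shimura varieties of $\BV$. They are connected over $E$. We take $K$ neat; this loses nothing, since pullback to a neat level is injective on all the class groups below.

From now on we exclude the case of modular curves, in which $F=\BQ$, $n=1$ and $\BV$ is isotropic at every finite place. So either $X_K$ is proper, or $F=\BQ$ and $n\ge2$. Let $\ol X_K$ be $X_K$ in the first case, and its smooth toroidal compactification in the second. The Hodge bundle $L$ extends to $\ol X_K$, and the boundary divisors have $L$-degree $0$.

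For $x\in\BV^{\infty,t}$, the divisor $Z(x)$ is the pushforward of the Shimura variety of $x^\perp$ of level $K\cap U(x^\perp)$. For $\phi\in\cS_+^K$, put $Z(\phi)=\sum_{x\bmod K}\phi(x)Z(x)$. This is compatible with pullbacks and with the action of $H$. For $\phi\in\cS(\BV^\infty)^K$, put $Z_t(\phi)=Z(\phi|_{\BV^{\infty,t}})$.

We use two known facts. The first is Liu's theorem \cite[Theorem 3.5]{Liu}:
\begin{equation}\label{Liu}
-\omega(g)\phi(0)[L]+\sum_{t\in F_{>0}}[Z_t(\omega(g^\infty)\phi)]\sW_t(g_\infty)\in\mathcal A_{\rm hol}\otimes\Pic(X_K)_\BC .
\end{equation}
The second is the geometric Siegel--Weil formula (\cite[Corollary 10.5]{Kud97}, \cite[Remark 4.2.5]{Qiu}):
\begin{equation}\label{deg}
d(x)=\sigma(Kx).
\end{equation}
It expresses the equality of the Tamagawa numbers of $U(V)$ and $U(x^\perp)$, and does not require properness.

By a \emph{meromorphic form} $\Psi$ we mean a formal product, with complex exponents, of nonzero rational sections of powers of $L$ on some $X_K$. Its weight $\wt\Psi$, its divisor and $\log\|\Psi\|$ are defined by linearity. If its divisor on $X_K$ is $Z(\phi)$, then $\wt\Psi=\int\phi\,d\sigma$ by \eqref{deg}. Moreover, $\Psi$ is determined by its divisor on $X_K$ up to locally constant factors, by properness or by Koecher's principle.

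Let $\fX_w=\varprojlim_K\ol X{}^{\rm an}_{K,\BC_w}$, with Berkovich spaces if $w$ is finite. It is a compact space with an action of $H$. Let $P$ be the CM cycle of $\BW$, divided by its degree. We also regard $P$ as a $U(\BW^\infty)$-invariant probability measure on each $\fX_w$. All probability measures used below give equal mass to the geometric components of $X_K$.

\subsection{Arithmetic divisors}
An arithmetic divisor on $\ol X_K$ is a divisor together with Green functions $g_w$ at all places. At finite places these come from models, and from a single model for almost all $w$. At infinite places we only ask for a Green function on $X_K$ that is integrable for the invariant volume. Let $\wh\Ch{}^1_\BC(\ol X_K)$ be the space of arithmetic divisors with complex coefficients, modulo principal ones. It contains the group $\wh\Ch{}^1_\BC(\cX)$ of \cite{Qiu} for every regular model $\cX$.

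By Dirichlet's unit theorem and the finiteness of the class number, the class of a family $(c_w)$ of locally constant functions depends only on the sum of their mean values. We identify the class with that number.

Let $\ol L$ be $L$ with an arbitrary adelic model metric at the finite places, and with a Petersson metric at the infinite places.

\begin{defn}\label{lifting}
A \emph{lifting} is a linear map $Z\mapsto\wh Z$ that extends divisors on $X_K$ to arithmetic divisors on $\ol X_K$, and has the following property. For each meromorphic form $\Psi$, the lift of its divisor differs from $(\operatorname{div}\Psi,(-\log\|\Psi\|_w)_w)$ by a family of locally constant functions.
\end{defn}

Liftings exist: choose arbitrary extensions on a complement of the divisors of meromorphic forms. On a regular model with $\ol L$ ample, the normalized admissible extension is a lifting. Indeed, the arithmetic divisor of $\Psi$ is admissible, and admissible extensions are unique up to locally constant functions \cite[Appendix A]{Qiu}. We write $g_{Z,w}$ for the Green functions of $\wh Z$.

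\subsection{Hodge--Tate periods}
Fix finite places $w\mid v\mid p$. Put $C=\BC_w$, with its embedding $\tau:E\to C$.

\subsubsection{The period map}
Choose a CM type $\Phi\ni\tau$. If $v$ is split, let it contain all embeddings that induce $w$. Fix a polarized abelian variety $A_0/C$ with CM by $\cO_E$ whose Lie algebra has type $\Phi$. By \cite[Section 3]{RSZ}, $X_{K,C}$ parametrizes polarized abelian varieties $A$ with $E$-action, up to quasi-isogeny, whose Lie algebra has type $(n+1)\Phi-\tau+\ol\tau$, together with a $K$-orbit of isometries $\Hom_E(\wh VA_0,\wh VA)\cong\BV^\infty$. (Depending on sign conventions, the $E$-action on $\BV$ may have to be conjugated. This changes neither $H$, nor $q$, nor $Z(x)$.) The divisor $Z(x)$ is the locus where $x$ comes from $\Hom^0_E(A_0,A)$. The bundle $L$ is the $\tau$-part of $\omega_{A^\vee}$.

Put $U=\BV_w\otimes_{E_w}C$ and $\BP=\operatorname{Proj}\operatorname{Sym}U$. The $\tau$-part of the Hodge--Tate sequence
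\[
0\to\Lie A(1)\to V_pA\otimes C\to\omega_{A^\vee}\to0
\]
attaches to each $x\in U$ a section $\HT(x)=\HT_w(x)$ of $L$ on $\fX_w$, well defined up to one overall scalar. These sections have the following properties; see \cite{Sch,CS}, and \cite[Section 1]{PS} for the boundary.
\begin{itemize}
\item[(HT1)] $\HT$ is linear and $H$-equivariant, and the $\HT(x)$ have no common zero. So they define a continuous map $\pi:\fX_w\to\BP^{\rm an}$.
\item[(HT2)] For every $\epsilon>0$, some $\ol X{}^{\rm an}_{K,C}$ has a finite affinoid covering on each member of which $\HT(x)$ is within $\epsilon$ of an analytic section of $L$.
\item[(HT3)] $\HT(x)$ vanishes on the tower of $x^\perp$. If $A$ has bad reduction at a point, then $X_K$ is not proper, and there $\ker\HT=e^\perp$ for an isotropic $e\in\BV_{\ol w}-\{0\}$.
\end{itemize}
Property (HT2) holds because, modulo $p^N$, the Hodge--Tate map is given by Cartier duality on $A[p^N]$. For (HT3), note that a toric part contributes every embedding of $E$ to $\Lie A$. So $F=\BQ$, and the Tate module of the torus gives an isotropic line at every finite place. At $p$ it is killed by the Hodge--Tate map.

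\subsubsection{Hodge--Tate measures}
A nef model metric on $L$ at finite level defines a probability measure $c_1^n/\deg X_K$ on $\fX_w$. We refer to \cite{Gub,CT} for these measures, for integration by parts and for the Poincar\'e--Lelong formula.

\begin{defn}
A \emph{Hodge--Tate measure} is the measure of a nef model metric that is the pullback by $\pi$ of a continuous metric on $\cO(1)$. It is \emph{ordinary} if at every point of its support, $\ker\HT=e^\perp$ for an isotropic $e\in\BV_{\ol w}-\{0\}$.
\end{defn}

Hodge--Tate measures are $H^v$-invariant, and $H_v$ permutes them. For an $\cO_C$-lattice $M\subset U$, the \emph{lattice metric} is defined by $\max_{x\in M}\|\HT(x)\|=1$; compare the modified Hodge bundle of \cite{PS}. By Lemma \ref{prop}, it gives a Hodge--Tate measure whose image under $\pi$ is the Dirac mass at the Gauss point of $M$.

We will use the theorem of Scholze and Weinstein \cite[Theorem B]{SW}. For $C'$ complete and algebraically closed, it says that $p$-divisible groups over $\cO_{C'}$ are equivalent to pairs consisting of a Tate module and a Hodge--Tate filtration.

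\begin{lem}\label{Hodge}
Let $\cX$ be a projective model of $\ol X_{K,C}$ over which $A$ extends to a semi-abelian scheme. Then the measure of $\frac12\det\omega_{A^\vee}$ is a Hodge--Tate measure. It is ordinary if $\cX$ is smooth, $v$ is nonsplit and $\BV_v$ is isotropic.
\end{lem}
\begin{proof}
The bundle $\det\omega_{A^\vee}$ is nef, and on the generic fiber it is $L^2$ up to torsion. At a point $z$, the Hodge--Tate filtration is given by $\pi(z)$ at $\tau$, by its annihilator at $\ol\tau$, and is trivial at the other embeddings. So its Pl\"ucker coordinates, which generate $\det\omega_{A^\vee}$, are proportional to the products $\HT(x_i)\HT(x_j)$, for a basis $x_i$ of $U$. The metrics defined by these two families of sections have numerically equivalent reductions. By the local Hodge index theorem \cite[Theorem 2.1]{YZ}, they differ by a locally constant factor, which does not affect measures.

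By Scholze--Weinstein, the integral structure of $\omega_{A^\vee}$ is determined by the filtration. (At a point of bad reduction, apply this to the Raynaud extension.) So the norms of the Pl\"ucker coordinates depend only on $\pi(z)$. This proves the first claim.

For the second, put $f=[E_w:\BQ_p]$. The map $\pi$ is surjective by Lemma \ref{prop}, and $H^v$ is transitive on the components of $X_{K,C}$. So each component has a point with $\ker\HT=e^\perp$ for some isotropic $e$. There, by Scholze--Weinstein, the line $E_we$ defines a subgroup of $A[w^\infty]$ of height $f$ and dimension $f/2+1$. It has slope $\frac12+\frac1f$. (In case of bad reduction, $f=2$ and the subgroup comes from the torus, which lifts to every formal deformation.) The special fiber of each component is irreducible. By semicontinuity, $A[w^\infty]$ has a slope $\ge\frac12+\frac1f$ at its generic point.

Embed the local ring of this generic point in a complete discrete valuation ring with algebraically closed residue field. In $D_{\rm cris}(V_wA)$, let $D'$ be the part corresponding to the slopes $\ge\frac12+\frac1f$, and let $r\ge1$ be its rank over $E_w$. Then $t_N(D')\le-rf/2-r$. The type of $\Lie A$ gives $t_H(D')\ge-rf/2-1$. Weak admissibility forces $r=1$ and equality throughout. So $D'$ comes from a Galois stable line $E_we'$, which lies in the Hodge--Tate filtration both at $\tau$ and at $\ol\tau$. This says that $\ker\HT=e'^\perp$ and that $e'$ is isotropic.
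\end{proof}

Call $v$ \emph{good} if it is split, or if $p$ is odd and unramified in $E$ and $\Lambda$ is self-dual above $p$.

\begin{lem}\label{smooth}
Let $v$ be good, and let $K=U(\Lambda_v)K^v$ with $K^v$ small. Then $\ol X_{K,C}$ has a smooth projective model as in Lemma \ref{Hodge}, and its measure is ordinary.
\end{lem}
\begin{proof}
For $F=\BQ$ the model is constructed in \cite{Lan}. For $F\ne\BQ$ and $v$ inert, see \cite[Theorem 4.1]{RSZ}. Deeper level at another place $v'\mid p$ gives a finite \'etale cover, since there $\Hom_{\cO_E}(A_0[v'^\infty],A[v'^\infty])$ is a lisse sheaf. For inert $v$, Lemma \ref{Hodge} shows that the measure is ordinary.

For split $v$ we give the argument, because no condition at the other places above $p$ is allowed. By the choice of $\Phi$, $A[\ol w^\infty]$ is a strict $\cO_{F_v}$-module of dimension $1$ and height $n+1$, and $A[w^\infty]$ is its dual. Assume $F\ne\BQ$. Let $E'$ be a large finite extension of $\breve E_w$, and let $\cX$ be the normalization in $X_{K,E'}$ of the Siegel moduli scheme over $\cO_{E'}$. It is projective by (HT3). By the reduced fiber theorem, we may assume that it stays normal when $E'$ is enlarged.

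Let $\mathcal R$ be the completed local ring at a closed point, and lift that point to some $z\in\cX(\cO_{E'})$. By Drinfeld \cite{Dri}, the deformation ring of $A[\ol w^\infty]$ is $\mathcal R_0=\cO_{E'}[[t_1,\dots,t_n]]$, and we have a map $\mathcal R_0\to\mathcal R$. Over $\mathcal R_0$, take the product of the universal deformation, its dual, and the constant groups $A_z[v'^\infty]$ for $v'\ne v$. Serre--Tate theory turns it into a polarized abelian scheme with $\cO_E$-action, whose generic fiber inherits a level structure from $z$. By normality we get a map $\mathcal R\to\mathcal R_0$, which is left inverse to the first one. It is a surjection between domains of the same dimension, hence an isomorphism. So $\cX$ is smooth.

For any $F$, the universal deformation generically has \'etale rank $n$ in characteristic $p$. The Tate module of its connected part is then a rational line in $\BV_{\ol w}$ that gives the Hodge--Tate filtration. So the measure is ordinary.
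\end{proof}

We call this model and its measure \emph{standard}. By spreading out (there are finitely many CM types), $\ol L$ comes from the standard model for almost all $w$.

\subsubsection{Jensen formula}
Let $\Psi$ be a meromorphic form with divisor $Z(\phi)$, where $\phi\in\cS_+$. The function
\[
f_{\Psi,w}=\log\|\Psi\|_w-\int\phi(x)\log\|\HT_w(x)\|_w\,d\sigma(x)
\]
on $\fX_w$ does not depend on the metric, because $\wt\Psi=\int\phi\,d\sigma$.

\begin{prop}\label{Jensen}
Let $\mu$ be a Hodge--Tate measure. Then $\log\|\HT(x)\|$ is $\mu$-integrable for every nonzero $x\in U$, and $\int f_{\Psi,w}\,d\mu$ is independent of $\mu$.
\end{prop}
\begin{proof}
Let $\mu$ come from $\ol L_1$, and let $\ol L_0$ be a lattice metric, with measure $\mu_0$. Write $\|\cdot\|_1=e^{-g}\|\cdot\|_0$ and $\Omega=\sum_{j=0}^{n-1}c_1(\ol L_0)^jc_1(\ol L_1)^{n-1-j}$. Let $\av_Y$ denote the integral over (the closure of) $Y$ divided by $\deg Y$; it does not depend on the level.

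For $\epsilon\in|C^\times|$, put $l_\epsilon=\log\max(\|\HT(x)\|_0,\epsilon)$. Then $e^{-l_\epsilon}\|\cdot\|_0$ is another lattice metric $\ol L_\epsilon$. Integration by parts gives
\begin{equation}\label{parts}
\int l_\epsilon\,d(\mu-\mu_0)=\av_X\big(g\,c_1(\ol L_\epsilon)\,\Omega\big)-\av_X\big(g\,c_1(\ol L_0)\,\Omega\big).
\end{equation}
The right side is bounded as $\epsilon\to0$, and $\int l_\epsilon\,d\mu_0$ is eventually constant. Integrability follows by monotone convergence.

Now let $x\in\BV^{\infty,t}$. Let $g',\ol M_1,\dots,\ol M_{n-1}$ be a model function and model metrics on $L$, all pulled back from continuous ones on $\BP$. We claim that
\begin{equation}\label{claim}
\lim_{\epsilon\to0}\av_X\Big(g'c_1(\ol L_\epsilon)\prod c_1(\ol M_i)\Big)=\av_{Z(x)}\Big(g'\prod c_1(\ol M_i)\Big).
\end{equation}
Suppose first that they are pulled back from model functions and model metrics on $\BP$. Apply Lemma \ref{prop} to the tower of $\BV$ with the space $U$, and to the tower of $x^\perp$ with the space $U/Cx$, as (HT3) permits. Then \eqref{claim} becomes the Poincar\'e--Lelong formula for the hyperplane $x=0$ of $\BP$.

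In general, model functions are dense among the continuous functions on $\BP^{\rm an}$, and we pass to the limit in one variable at a time. When the other variables are fixed, both averages are Lipschitz in the remaining variable for the sup norm, uniformly in $\epsilon$. Indeed, after integration by parts, a change of that variable is integrated against a product of Chern forms. This product has bounded total variation, because $\ol L_\epsilon$ is nef and the fixed factors are differences of nef ones. This proves \eqref{claim}.

By \eqref{parts} and \eqref{claim},
\[
\int\log\|\HT(x)\|_0\,d(\mu-\mu_0)=\av_{Z(x)}(g\,\Omega)-\av_X\big(g\,c_1(\ol L_0)\,\Omega\big).
\]
On the other hand, the Poincar\'e--Lelong formula on $\ol X_K$ and \eqref{deg} give
\[
\int\log\|\Psi\|_0\,d(\mu-\mu_0)=\int\phi(x)\Big(\av_{Z(x)}(g\,\Omega)-\av_X\big(g\,c_1(\ol L_0)\,\Omega\big)\Big)d\sigma(x).
\]
Boundary divisors do not contribute, since on them $\Omega$ is a nonnegative measure of mass $0$. So $\int f_{\Psi,w}\,d(\mu-\mu_0)=0$.
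\end{proof}

\subsection{Modularity theorems}
Let $\mu=(\mu_w)$ be a family of $K$-invariant probability measures. We take the invariant volume at infinite places and a Hodge--Tate measure at finite places, the standard one for almost all $w$. No other relation between $\mu$ and $\ol L$ is assumed.

On the support of $P$, the kernel of $\HT_w$ is spanned by $V^\sharp$. So
\[
\rho_v=\sum_{w|v}\int\log\|\HT_w(x)\|_w\,dP-\log|q(x_1)|_v
\]
does not depend on $x\in\BV_v$ with $q(x_1)\neq0$. Define
\begin{equation}\label{uv}
u_v(x)=\sum_{w|v}\int\log\|\HT_w(x)\|_w\,d\mu_w-\rho_v .
\end{equation}
This function is independent of the scaling of $\HT_w$. It is $K_v$-invariant, and $u_v(ax)=u_v(x)+\log|a|_{E_v}$. In particular, it is locally constant where $q\ne0$. Define $\ell(x)$ and $\fa$ by \eqref{ell} and \eqref{fa}.

\begin{thm}\label{main}
Given any lifting, put $e(x)=-d(x)\ell(x)-\sum_w\int g_{Z(x),w}\,d\mu_w$. Then for every $\phi\in\cS(\BV^\infty)^K$, the series
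\[
\omega(g)\phi(0)\big(-[\ol L]+\fa\big)+\sum_{\substack{x\bmod K\\q(x)\in F_{>0}}}\omega(g^\infty)\phi(x)\big([\wh Z(x)]+e(x)\big)\sW_{q(x)}(g_\infty)
\]
on $G(\BA_F)$ lies in $\mathcal A_{\rm hol}\otimes\wh\Ch{}^1_\BC(\ol X_K)$.
\end{thm}

For the normalized admissible extension, the archimedean part of $e(x)$ is $-d(x)\log\Nm q(x)$, whatever the model. The $v$-part is zero for almost all $v$. So the theorem solves Problems 4.3.3 and 4.3.4 of \cite{Qiu}.

If $\mu$ is ordinary at all finite places, put
\[
D_v(\phi_v)=\int_{\BV_v}\wh\phi_v(x)\big(\lambda_v(1)-u_v(x)\big)\,dx,\qquad D(\phi)=\sum_{v\nmid\infty}D_v(\phi_v)\,\phi^v(0)
\]
for pure tensors, and extend linearly. We will see that the sum is finite. By the homogeneity of $u_v$,
\begin{equation}\label{scale}
D_v(\phi_v(a\,\cdot))=D_v(\phi_v)-\phi_v(0)\log|a|_{E_v}.
\end{equation}

\begin{thm}\label{main2}
Assume that $\mu$ is ordinary at all finite places, and that $\int g_{Z,w}\,d\mu_w=0$ for all $Z$ and $w$. Then for every $\phi\in\cS(\BV^\infty)^K$, the series
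\begin{multline*}
\omega(g)\phi(0)\big(-[\ol L]+\ol L\cdot P+\mathsf h-\lambda(1)+\log\delta(g^\infty)\big)+D(\omega(g^\infty)\phi)\sW_0(g_\infty)\\
+\sum_{t\in F_{>0}}\Big([\wh Z_t(\omega(g^\infty)\phi)]\sW_t(g_\infty)+E'_{t,\rm f}(0,g,\phi)+E_t(0,g,\phi)\log\Nm t\Big)
\end{multline*}
lies in $\mathcal A_{\rm hol}\otimes\wh\Ch{}^1_\BC(\ol X_K)$.
\end{thm}

The non-constant terms are those of \cite[Definition 4.4.13]{Qiu}.

\begin{cor}\label{conj}
Conjecture 4.4.17 of \cite{Qiu} holds with the constant term of Theorem \ref{main2}. It is false with any constant term $\omega(g)\phi(0)(-[\ol L]+a)$ in which $a$ is independent of $\phi$.
\end{cor}
\begin{proof}
Qiu's line bundles are pulled back from the level of the lattice stabilizer, where his model is smooth \cite[Lemma 4.4.6]{Qiu}. At a nonsplit place, $\BV_v$ is isotropic, and the model carries the abelian scheme after a finite base change \cite[Section 4.4.1 and Appendix B]{Qiu}. So Lemma \ref{Hodge} applies, with the CM type used there. At a split place the model is the standard one, since a smooth projective model with ample canonical bundle is unique \cite{MM}. Hence all the measures are ordinary, and Theorem \ref{main2} applies.

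A holomorphic form of positive weight is determined by its non-constant terms. Take $\phi$ with $\phi(0)\ne0$, and replace it by $\phi(\varpi_v\,\cdot)$ at a split place $v$. This preserves the level and $\phi(0)$, but changes $D(\phi)$, by \eqref{scale}. So no $a$ works for both functions.
\end{proof}

Such a pair of functions is also allowed in \cite[Theorems 1.1.1 and 4.4.21]{Qiu}, whose constant terms must therefore be corrected in the same way.

\section{Product formula}

\subsection{Formula}
\begin{thm}\label{product}
(1) For almost all $v$, we have $u_v(x)=\lambda_v(1)-\lambda_v(n+1)$ for every $x\in\Lambda_v$ of unit norm.

(2) If $\Psi$ is a meromorphic form with divisor $Z(\phi)$, where $\phi\in\cS_+$, then
\[
\sum_w\int\log\|\Psi\|_w\,d\mu_w=\int\phi(x)\big(\ell(x)-\fa\big)\,d\sigma(x).
\]
\end{thm}

The proof is given in Section \ref{Intersections}.

\begin{rmk}
If $X_K$ is proper and $\mu$ is the measure of $\ol L$, the left side of (2) is a difference of heights. This gives a check on \eqref{fa}. Insert the value of $\ol L\cdot P$ from \cite[Theorem 1.1]{Guo2}. Then, up to terms at the primes ramified in $E/F$, $\fa$ is the difference of the modular heights in dimensions $n$ and $n-1$ given by \cite[Theorem 1.1]{Guo3}.
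\end{rmk}

\subsection{Proof of the modularity theorems}
\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\sum c_i[Z(x_i)]=c[L]$ in $\Pic(X_K)_\BC$. Then $\sum c_iZ(x_i)$ is the divisor of a form $\Psi$ of weight $c=\sum c_id(x_i)$. By Definition \ref{lifting},
\[
\sum c_i[\wh Z(x_i)]-c[\ol L]=\sum_w\int\Big(\sum c_ig_{Z(x_i),w}+\log\|\Psi\|_w\Big)d\mu_w .
\]
By Theorem \ref{product}, the right side is $-\sum c_ie(x_i)-c\,\fa$. Hence
\[
[L]\mapsto[\ol L]-\fa,\qquad [Z(x)]\mapsto[\wh Z(x)]+e(x)
\]
defines a linear map on the span of these classes. Apply it to \eqref{Liu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $\mu$ is ordinary, $u_v$ is, up to a constant, a sum over $w\mid v$ of averages of the functions $\log|\langle x,e\rangle|_w$ with $e$ primitive and isotropic. These functions are locally integrable, and the Fourier transform of each is supported on the line $E_ve$. So $D_v$ is supported on $\{q=0\}$, and is invariant under all $\omega(n(b))$. Together with \eqref{scale}, this shows that
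\[
f_v(g)=D_v(\omega(g)\phi_v)+\log\delta_v(g)\cdot\omega(g)\phi_v(0)
\]
lies in the same principal series as $\omega(g)\phi_v(0)$.

We have $D_v(\omega(\mathsf w)\varphi)=\gamma_v\int\varphi\,(\lambda_v(1)-u_v)\,dx$. By Fourier inversion, the Whittaker integral $W_t$ of the $g$-translate of $f_v$ is therefore
\begin{equation}\label{Wf}
W'_{v,t}(0,g,\phi_v)+\int_{\BV_v^t}\omega(g)\phi_v\,\big(\lambda_v(1)-u_v\big)\,d_tx ,
\end{equation}
where $W_{v,t}(s,g,\phi_v)$ is the Whittaker integral of $\delta_v^s\,\omega(\cdot)\phi_v(0)$ at $g$. For almost all $v$, the section $f_v$ is a multiple of the spherical one. For $t=1$ and $g=1$, the logarithmic derivative of $W_{v,t}$ is $-\lambda_v(n+1)$, so \eqref{Wf} vanishes by Theorem \ref{product}(1). Hence $f_v=0$ for almost all $v$, and $D(\phi)$ is a finite sum.

Let $\mathcal C$ be the Eisenstein series of the section $f(g)=\sum_{v\nmid\infty}f_v(g_v)\,\omega(g^v)\phi^v(0)$. Every $\BV_v$ with $v$ finite is isotropic, so $n\geq2$ or $F\ne\BQ$. The archimedean Whittaker integrals vanish for $t_v\le0$. The finite part of the intertwining operator has at most a simple pole, and only for $n=1$. Thus $\mathcal C$ lies in $\mathcal A_{\rm hol}$ and has constant term $f$. Likewise, $E(0,g,\phi)$ lies in $\mathcal A_{\rm hol}$ and has constant term $\omega(g)\phi(0)$. By \eqref{Wf}, \eqref{Et} and \eqref{ell},
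\begin{multline*}
\mathcal C_t(g)=E'_{t,\rm f}(0,g,\phi)+\big(\log\Nm t+\lambda(n+1)\big)E_t(0,g,\phi)\\+\sW_t(g_\infty)\int_{\BV^{\infty,t}}\omega(g^\infty)\phi\cdot\ell\,d\sigma .
\end{multline*}
Adding $\mathcal C-\lambda(n+1)E(0,\cdot,\phi)$ to the series of Theorem \ref{main} gives the series of Theorem \ref{main2}.
\end{proof}

\section{Intersections}\label{Intersections}

We now prove Theorem \ref{product}. We construct a sequence of forms, compare $\mu_w$ with $P$ on it at each place, and pass to the limit.

\subsection{Set-up}
\begin{lem}\label{Q}
Suppose that $K=K_0K^{v_0}$. There is a polynomial $Q$ with $Q(1)=1$ such that $Q(T)$ maps $\Pic(X_K)_\BC$ into $\BC[L]$.
\end{lem}
\begin{proof}
The space $\Pic(X_K)_\BC$ is finite-dimensional, by the theorems of Mordell--Weil and N\'eron--Severi. So it suffices to show that $T-1$ is invertible on its quotient by $\BC[L]$.

Classes in $H^1$ and $H^2$ of $X_K(\BC)$ that come from $\ol X_K$ have unique square-integrable harmonic representatives. (In the non-proper case this is Zucker's theorem for ball quotients \cite[Section 6]{Zuc}.) On these forms $T$ is self-adjoint. A form fixed by $T$ is $H_0$-invariant, hence $SU(n,1)$-invariant by strong approximation. So it is zero in degree $1$, and a locally constant multiple of $c_1(L)$ in degree $2$. It follows that $T-1$ is invertible on $\Pic^0\otimes\BQ$. It also follows that the fixed classes of divisors over $E$ in $H^2$ are the multiples of $c_1(L)$, since the Galois group permutes the components transitively.
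\end{proof}

Let $S_0$ be a finite set of finite places outside which $v$ is good, $K_v=U(\Lambda_v)$, and both $\ol L$ and $\mu$ are standard. Fix $t\in F_{>0}$. Take $S\supset S_0$, $v_0$ and $\phi$ as in \ref{test}, and restrict $\phi$ to $\BV^{\infty,t}$. It is invariant under a neat group whose components are $U(\Lambda_v)$ except at the nonsplit $v\in S$. With $Q$ as in Lemma \ref{Q} for this group, put $\phi_k=T^kQ(T)\phi$. Choose $\Psi_0$ with divisor $Z(\phi_0)$, and put $\Psi_k=T^k\Psi_0$. These forms have the same weight $\varkappa=\int\phi\,d\sigma>0$. By \eqref{reg}, their divisors avoid $P$. Put
\[
i_v(k)=\sum_{w|v}\int\log\|\Psi_k\|_w\,d(\mu_w-P).
\]
Multiplying the metric by a locally constant function does not change $i_v(k)$.

\begin{prop}\label{local}
As $k\to\infty$, the following hold.
\begin{enumerate}
\item For finite $v\notin S$, $i_v(k)=0$ if $v$ is split, and $i_v(k)=\Theta_v(\phi_k)$ if $v$ is inert.
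\item For $v\in S$, $i_v(k)=\int\phi_k\,\big(u_v-\log|q(x_1)|_v\big)\,d\sigma+o(1)$.
\item For $v\mid\infty$, $i_v(k)=\Theta_v(\phi_k)-\varkappa N_v+o(1)$.
\end{enumerate}
\end{prop}

By \eqref{uv}, part (2) will follow once we show, for $w\mid v$, that
\begin{equation}\label{goal}
\int f_{\Psi_k,w}\,d(\mu_w-P)\longrightarrow0 .
\end{equation}

\subsection{Proof of Proposition \ref{local}}
On the standard model, the $w$-term of $i_v(k)$ is $\log q_w$ times the intersection number of the Zariski closures of $Z(\phi_k)$ and $P$. At a point of $P$, the abelian variety is isogenous to $A_1\times(A_0\otimes V^\sharp)$, where $A_1$ has CM type $\Phi-\tau+\ol\tau$. We denote reductions by a bar.

\subsubsection{Split places}
Here $\ol A_0[\ol w^\infty]$ is \'etale and $\ol A_1[\ol w^\infty]$ is connected. So $\Hom^0_E(\ol A_0,\ol A)=V^\sharp$ at the reduction of a point of $P$. Apply \eqref{reg} at a nonsplit place of $S$ that is prime to $p$. It shows that the closures of $Z(\phi_k)$ and $P$ are disjoint. This proves (1) for split $v$.

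Now let $v\in S$ be split. By Proposition \ref{Jensen}, we may assume in \eqref{goal} that $\mu_w$ is standard, and we compute with the pulled-back metric that defines it. Then $\int\log\|\Psi_k\|_w\,d(\mu_w-P)=0$, as just shown. The other term of $f_{\Psi_k,w}$ is a $U(\Lambda_v)$-invariant function of $\pi(z)$. Both $\mu_w$ and $P$ lie over $\BP(E_w)$, which is a single $U(\Lambda_v)$-orbit. So the integral in \eqref{goal} is zero for every $k$.

\subsubsection{Inert places outside $S$}
This is the computation of \cite[Section 6.1.1]{Qiu}, which involves only the standard model at $w$. The Kudla--Rapoport divisors are flat \cite[Proposition 3.5]{KR}, so they give the closure of $Z(\phi_k)$. At the point of $P$ indexed by $h\in U(\BW^\infty)$, we have $\Hom_E^0(\ol A_0,\ol A)=V^{(v)}$. The branches of the divisor there are indexed by the $y\in V^{(v)}$ of norm $t$ with $q(y_1)\in\cO_{F_v}$ and $y_2\in\Lambda_{2,v}$, and they have weights $\phi_k^v(h^{-1}y)$. By Gross's theorem on canonical liftings \cite[Proposition 3.3]{Gro}, the branch of $y$ meets the CM point with multiplicity $(v(q(y_1))+1)/2$. As $q_w=q_v^2$, averaging over $h$ gives $\Theta_v(\phi_k)$.

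\subsubsection{Nonsplit places in $S$}
The support of $P$ lies in a single fiber $Y$ of $\pi$. Let $H^p$ be the prime-to-$p$ part of $H$. The next lemma is a form of Rapoport--Zink uniformization; compare \cite[Section 4]{CS}. We include a proof because the ramification is arbitrary.

\begin{lem}\label{fiber}
There are a totally definite hermitian space $V'$, isomorphic to $\BV$ at the finite places prime to $p$, and a continuous $H^p$-equivariant surjection $[U(V')]\to Y$.
\end{lem}
\begin{proof}
Let $B$ be the abelian variety at a point of $P$. The embeddings $\tau$ and $\ol\tau$ induce the same place. So for each $w'\mid p$, the group $\ol B[w'^\infty]$ is isoclinic with the slope of $\ol A_0[w'^\infty]$.

Let $z\in Y$ be defined over a complete algebraically closed field $C'$. By (HT3), $A_z$ has good reduction. By Scholze--Weinstein, the level structures give a quasi-isogeny $\beta_z:A_z[p^\infty]\to B[p^\infty]$ over $\cO_{C'}$ that respects the $E$-actions and polarizations.

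We claim that $V_z=\Hom^0_E(\ol A_0,\ol A_z)$ has dimension $n+1$. Spread out $\ol A_z$ over a normal variety over a finite field, keeping the slopes at each $w'$ constant. At a closed point, Frobenius acts semisimply on $\Hom_E(V_l\ol A_0,V_l\ol A_z)$, for $l\ne p$. Its eigenvalues are algebraic numbers of bounded degree with all absolute values equal to $1$. So they are roots of unity of bounded order. By Chebotarev, the monodromy group has finite exponent, hence is finite. The claim now follows from the Tate conjecture for homomorphisms over finitely generated fields (Tate, Zarhin, Mori).

Put $V'=\Hom^0_E(\ol A_0,\ol B)$. The spaces $V_z$ and $V'$ are totally positive. They are isometric away from $p$ by the level structures, and at $p$ by $\beta_z$. So they are isometric, and there is a quasi-isogeny $\alpha:\ol A_z\to\ol B$ that respects the structures.

Given $h=(h_p,h^p)\in U(V')(\BA_F^\infty)$, regard $h_p$ as a self-quasi-isogeny of $B[p^\infty]$ modulo $p$. Use it to glue $B\bmod p$ to $B[p^\infty]$. By Serre--Tate theory we get a polarized abelian scheme over $\cO_C$, up to isogeny. Give it the level structure of $B[p^\infty]$ at $p$, and the $h^p$-translate of that of $B$ away from $p$. This defines a point $z(h)\in Y$. The map $h\mapsto z(h)$ is $H^p$-equivariant and left invariant under $U(V')(F)$.

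It is also continuous. Indeed, by rigidity, an element of $U(V')(F\otimes\BQ_p)$ close enough to $1$ lifts to an automorphism of the $p$-divisible group modulo $p^N$ that is trivial on its $p^N$-torsion. So nearby $h$ give abelian schemes with level structures that are congruent modulo $p^N$.

Finally, $\alpha$ lifts to $\cO_{C'}/p^\epsilon$ for some $\epsilon>0$, by finite presentation. Then $\beta_z\alpha^{-1}$ is an $E$-linear self-quasi-isogeny of $B[p^\infty]$ modulo $p^\epsilon$. For small $\epsilon$ this group is constant. Each of its $w'$-parts is isoclinic, so the quasi-isogeny is constant too \cite[Section 4.1]{CS}. It gives $h_p$, and comparing level structures through $\alpha$ gives $h^p$. By Serre--Tate theory, $z=z(h)$.
\end{proof}

Put $f=f_{\Psi_0,w}$. Since $v_0\nmid p$, we have $f_{\Psi_k,w}=T^kf$ and $\int T^kf\,d\mu_w=\int f\,d\mu_w$. By \eqref{reg}, $\HT(x)$ has no zero on $Y$ for $x\in\operatorname{supp}\phi_0$. By (HT3), the divisor of $\Psi_0$ on $\ol X_K$ does not meet $Y$ either. So $f$ is continuous near $Y$.

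Let $\nu_j$ be the measure of the lattice $\Lambda_{1,w}\oplus p^{-j}\Lambda_{2,w}$. The Gauss points of these lattices converge to $\pi(Y)$. So every neighborhood of $Y$ contains the support of $\nu_j$ for large $j$. A cluster point $\nu$ of the $\nu_j$ is thus an $H^p$-invariant probability measure on $Y$. Proposition \ref{Jensen} gives
\[
\int f\,d\mu_w=\int f\,d\nu_j=\int_Yf\,d\nu .
\]

By Lemmas \ref{fiber} and \ref{equi}, $T^kf$ converges uniformly on $Y$ to a function $f^\flat$ whose pullback to $[U(V')]$ factors through the determinant. By weak approximation, $\det U(\BW^{\infty,p})$ is dense in $[U(1)]$. So suitable convex combinations of $U(\BW^{\infty,p})$-translates of $f^\flat$ converge uniformly to a constant. Both $\nu$ and $P$ are invariant under this group. Therefore
\[
\lim_{k\to\infty}\int T^kf\,dP=\int f^\flat\,dP=\int f^\flat\,d\nu=\int f\,d\nu=\int f\,d\mu_w ,
\]
which is \eqref{goal}.

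\subsubsection{Infinite places}
At $v\mid\infty$, the Shimura variety, its special divisors and $P$ are uniformized by means of $V^{(v)}$ \cite[Lemma 5.5]{LL}. For a negative line $z$, let $R_y(z)=|\langle y,z\rangle|^2/|\langle z,z\rangle|$. Kudla's Green function for $Z(\phi_k)$ (see \cite[Section 4C]{Liu}) is
\[
\xi_k(z,h)=\sum_{y\in V^{(v)},\,q(y)=t}\phi_k(h^{-1}y)\,\mathrm E_1(4\pi R_y(z)).
\]
Clearly $\int\xi_k\,dP=\Theta_v(\phi_k)$. On the ball, $c_1(\ol L)^n$ is $n!\,\pi^{-n}(1-|z|^2)^{-n-1}$ times Lebesgue measure. So the tube $R_y\le t_v\rho$ has $(1+\rho)^n-1$ times the volume of the divisor at its core. By unfolding and \eqref{deg}, $\int\xi_k\,d\mu_w=\varkappa N_v$.

The function $f=\log\|\Psi_0\|_w+\xi_0$ is smooth on $X_K(\BC)$, and $T^kf=\log\|\Psi_k\|_w+\xi_k$. Moreover, $f$ is integrable. In the non-proper case this holds because $n\ge2$: near a boundary divisor $\zeta=0$, the volume density is $O(|\zeta|^{-2}|\log|\zeta||^{-n-1})$, and the logarithm of the metric is $O(\log|\log|\zeta||)$.

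For $j\ge1$, the $j$-th power of the Laplacian takes $f$ to a constant plus a series like $\xi_0$, with $\mathrm E_1(4\pi R)$ replaced by $e^{-4\pi R}$ times a polynomial in $R$. These series are integrable, by the same unfolding. Since $T$ commutes with the Laplacian and contracts $L^1$, elliptic estimates bound the $T^kf$ in $C^1$ on compact sets. So the convergence in Lemma \ref{equi} is locally uniform, and the limit is locally constant. Hence $\int T^kf\,d(\mu_w-P)\to0$, which is (3). \qed

\subsection{Proof of Theorem \ref{product}}
For $v\notin S_0$, the function $u_v$ is invariant under $U(\Lambda_v)$ and $\cO_{E_v}^\times$. So it takes a single value $u_v^0$ on the vectors of unit norm in $\Lambda_v$. Put $u_v^0=0$ for $v\in S_0$. Let $\cS_+^0\subset\cS_+$ be the space of those $\phi$ for which $Z(\phi)$ is the divisor of a meromorphic form $\Psi$. For such $\phi$, define
\[
\Delta(\phi)=\sum_w\int\log\|\Psi\|_w\,d\mu_w-\int\phi\sum_{v\nmid\infty}(u_v-u_v^0)\,d\sigma .
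\]
By the product formula for number fields, this is independent of the choice of $\Psi$.

The functional $\Delta$ is $H$-invariant. This is clear for the archimedean terms. The terms above a finite place $v$ add up to $\sum_{w|v}\int f_{\Psi,w}\,d\mu_w$ plus a constant times $\wt\Psi$. This is invariant by Proposition \ref{Jensen}, because $H$ permutes the Hodge--Tate measures.

Extend $\Delta$ to $\cS_+$ by $\Delta(\phi)=\Delta(Q(T)\phi)$, with any $v_0$ and $Q$ as in Lemma \ref{Q}. Two choices at different places give commuting operators, and then
\[
\Delta(Q(T)\phi)=\Delta(Q'(T')Q(T)\phi)=\Delta(Q'(T')\phi).
\]
So the extension is well defined and linear. It is $H$-invariant, since $v_0$ can be taken outside any finite set. As $\BV^{\infty,t}$ is one orbit, there is a number $\Delta_t$ with $\Delta(\phi)=\Delta_t\int\phi\,d\sigma$ for all $\phi\in\cS(\BV^{\infty,t})$.

We compute $\Delta_t$ using the forms $\Psi_k$. By the definition of the height of $P$,
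\[
\sum_w\int\log\|\Psi_k\|_w\,dP=-\varkappa\,\ol L\cdot P .
\]
Only finitely many places contribute error terms in Proposition \ref{local}. Combining it with Proposition \ref{analytic}, we get
\begin{align*}
\sum_w\int\log\|\Psi_k\|_w\,d\mu_w&=\sum_vi_v(k)-\varkappa\,\ol L\cdot P\\
&=\int\phi_k\Big(\sum_{v\in S}u_v+C^S(t)-\ol L\cdot P\Big)d\sigma+o(1).
\end{align*}
On the support of $\phi_k$ we have $u_v=u_v^0$ for $v\notin S$, and $\Delta(\phi_k)=\varkappa\Delta_t$ for all $k$. Hence
\[
\Delta_t=\sum_{v\in S}u_v^0+C^S(t)-\ol L\cdot P .
\]
This holds for every sufficiently large $S$. Adding one place $v$ to $S$ gives $u_v^0=\lambda_v(1)-\lambda_v(n+1)$, which is (1). For $x\in\BV^{\infty,t}$ and $S$ large, we then have
\[
\Delta_t+\sum_v\big(u_v(x)-u_v^0\big)=\sum_{v\in S}u_v(x)+C^S(t)-\ol L\cdot P=\ell(x)-\fa .
\]
This is (2). \qed

\appendix
\section{Proportionality}

\subsection{Approximate morphisms to projective space}
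Let $(Y_i)$ be a tower of smooth projective varieties of pure dimension $r$ over $C$, with finite surjective transition maps of constant degree. Let $L$ be a compatible line bundle of positive degree. Let $U$ be a $C$-vector space of dimension $r+1$, and put $\BP=\operatorname{Proj}\operatorname{Sym}U$. Suppose that $U$ maps linearly to sections of $L$ on $\varprojlim Y_i^{\rm an}$ that have no common zero and satisfy (HT2). They define a map $\pi$ to $\BP^{\rm an}$, with $\pi^*\cO(1)=L$. Although $\pi$ is not algebraic, it satisfies the projection formula.

\begin{lem}\label{prop}
Model functions and model metrics on $\BP$ pull back to model functions and model metrics at finite level, and Fubini--Study metrics pull back to nef ones. For a model function $f$ and model metrics $\ol M_1,\dots,\ol M_r$ on $\BP$,
\[
\frac1{\deg Y_i}\int_{Y_i}\pi^*f\prod_jc_1(\pi^*\ol M_j)=\int_\BP f\prod_jc_1(\ol M_j).
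\]
In particular, $\pi$ is surjective.
\end{lem}
\begin{proof}
A Fubini--Study metric is given by $\max_j\|s_j\|=1$, for forms $s_0,\dots,s_N$ of the same degree without common zero. Its pullback does not change if the sections are replaced by good enough local approximations at finite level. So the pullback is a model metric \cite[Section 7]{Gub}. On a model that determines it, the reductions of the approximations glue to generating sections on the special fiber. So it is nef.

Fubini--Study metrics are closed under tensor product, and they generate all model metrics over $\BQ$. This proves the first assertion. By multilinearity, it also reduces the formula to the case where all $\ol M_j$ equal one Fubini--Study metric $\ol M$, given by $s_0,\dots,s_N$.

Choose coordinates on $\BP$, and put
\[
\operatorname{dist}(y,z)=\frac{\max_{a,b}|y_az_b-y_bz_a|}{\max_a|y_a|\,\max_b|z_b|}.
\]
Take $\epsilon\in C^\times$ so small that $\operatorname{dist}(y,z)\le|\epsilon|$ implies two things: $f(y)=f(z)$, and the points $(s_j(y))$ and $(s_j(z))$ of $\BP^N$ have the same reduction. Let $\ol N$ be the metric on $L\boxtimes\cO(1)$ over $Y_i\times\BP$ defined by the sections $y_az_b-y_bz_a$ and $\epsilon y_az_b$. Here $y$ is the value of $\pi$ on the first factor, and $i$ is large. Consider
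\[
\int_{Y_i\times\BP}f(y)\,c_1(y^*\ol M)^rc_1(\ol N)^r\qquad\text{and}\qquad\int_{Y_i\times\BP}f(z)\,c_1(z^*\ol M)^rc_1(\ol N)^r .
\]
By the projection formula for the two projections of $Y_i\times\BP$, these equal $\int_{Y_i}\pi^*f\,c_1(\pi^*\ol M)^r$ and $\deg Y_i\int_\BP f\,c_1(\ol M)^r$ respectively.

Both integrals are sums over the components $W$ of the special fiber of a fine enough model, and we compare them term by term. If $\operatorname{dist}(y,z)\le|\epsilon|$ at the point defined by $W$, the two terms agree by the choice of $\epsilon$.

Otherwise, $\ol N|_W$ is pulled back along a map to the Grassmannian of lines in the special fiber of $\BP$, and the line passes through the reductions of both $y$ and $z$. The reduction of $(y,(s_j(y)))$ ranges over a variety of dimension at most $r$, namely the special fiber of the closure of $\BP$ in $\BP^r_{\cO_C}\times\BP^N_{\cO_C}$. The lines through a point form a family of dimension $r-1$. So the first intersection number on $W$ is pulled back from a variety of dimension less than $2r$, and it vanishes. The same argument applies to the second one. This proves the formula.

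It follows that the closed image of $\pi$ contains every divisorial point, and these points are dense.
\end{proof}

\end{document}
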